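\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assume}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\U}{\mathcal U}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\vep}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\title{Universality of random matrix invariants in total variation:\\ a dimension criterion and applications to symmetry classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
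\begin{document}
\maketitle

\begin{abstract}
We give a criterion under which all invariants of a random matrix ensemble are simultaneously universal. Consider a tuple of matrices of size proportional to $n$, with independent entries that have smooth densities, and a group that acts by matrix multiplication and contains the orthogonal conjugations. Assume that generic orbits have codimension $o(n^2)$. We prove that the law of the orbit then depends only on the second and fourth moments of the entries, up to $O(n^{-1/2}\log n)$ in total variation. For arbitrary fourth moments this law is mutually contiguous with its Gaussian counterpart, and we identify the likelihood ratio. The condition on the codimension cannot be dropped. The criterion applies to the joint law of all eigenvalues in each of the 38 non-Hermitian symmetry classes, including complex symmetric, self-dual and elliptic matrices, and to matrix pencils and representations of tame quivers. The proof uses neither a local law nor a formula for an eigenvalue density.
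\end{abstract}

\section{Introduction}
Random matrices serve as models for systems whose interactions are too complicated to be specified in detail. Examples range from heavy nuclei and dissipative quantum systems to large ecological networks. Such a model is only useful if its predictions do not depend on the distribution chosen for the entries. This insensitivity is called universality, and it allows one to compute with Gaussian entries.

Universality is usually proved for one ensemble and one family of observables at a time. The observables are typically smooth functions of a few neighbouring eigenvalues, and the proof starts from resolvent estimates adapted to the ensemble. Two questions are left open by this approach. Does universality extend to \emph{every} event that can be expressed in terms of the spectrum? And which property of an ensemble is responsible for it? For entries with smooth densities we answer the first question in all symmetry classes, and we show that a count of dimensions is a sufficient answer to the second.

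\subsection{Key observations}
\subsubsection*{Invariants of a large group}
Let $M$ be a complex symmetric $n\times n$ matrix whose entries on and above the diagonal are independent. If we deform the law of the off-diagonal entries, keeping the mean and covariance fixed, then the probability of an event $A$ changes at the rate
\[
\E[\mathbf 1_A Z],\qquad Z=\sum_{a<b}u(M_{ab}),
\]
where $u$ is the logarithmic derivative of the density along the deformation. The variable $Z$ is of order $n$. However, if $A$ depends only on the spectrum, then $Z$ may be replaced by its conditional expectation given the spectrum. Universality in total variation requires this conditional expectation to be smaller than $Z$ by a factor of at least $n$.

The spectrum is constant on the orbits of the complex orthogonal group. Hence the divergence, with respect to the law of $M$, of any vector field tangent to the orbits has conditional expectation zero. The orbits have codimension $n$ in a space of complex dimension $n(n+1)/2$, so almost all directions are tangent. We will exploit this to remove from $Z$ one divergence after another. What remains is a polynomial in finitely many trace-like statistics of degree at most four.

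\subsubsection*{Orthogonal invariance alone}
It is tempting to use only the real rotations, since they preserve the Gaussian law. They do not suffice. If the entries are concentrated near a finite set, then one can recognise a rotated copy of $M$ by searching for a basis in which it is nearly discrete (Proposition~\ref{prop:fail}). The non-compact directions of the group are therefore essential. The difficulty is that in these directions the differential of the action can have many small singular values, about which a count of dimensions gives no quantitative information.

\subsection{Relevant previous works}
For Hermitian Wigner matrices, universality of local statistics follows from the four moment theorem of Tao \& Vu \cite{TV11} and from the dynamical method described in \cite{EY}. The fourth moment does influence the positions of individual eigenvalues \cite{TVnec}. For non-Hermitian matrices with i.i.d.\ entries, a four moment theorem for local correlations was proved in \cite{TV15}. The moment matching was removed at the edge in \cite{CES} and in the bulk in \cite{MO,Osman,DY}. Very recently, Cipolloni, Erd\H os \& Kolupaiev \cite{CEK} obtained the leading term of the number variance for complex i.i.d.\ matrices. Each of these results concerns a specific family of observables.

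Less is known in the presence of further symmetries. Non-Hermitian matrices fall into 38 symmetry classes \cite{BL,KSUS}. Complex symmetric and complex self-dual matrices are conjectured to define two universality classes different from the Ginibre class \cite{HKKU}; see \cite{Akemann} for recent evidence. For elliptic matrices a local law is available \cite{AK}. Byun, Kang, Lee \& Lee \cite[Section~1.2]{BKLL} expect the asymptotics of the number of real eigenvalues of such matrices to be universal.

Comparisons in total variation are known for Wishart matrices whose number of samples far exceeds the dimension \cite{BG}. There the entire matrix is close to a Gaussian one, which is not the case here.

Several of our tools are classical. We use the orthogonal decomposition of symmetric functions of an array into graph statistics \cite{Janson}; see \cite{KMW} for related expansions of orthogonally invariant polynomials. We also use cumulant expansions \cite{KKP}, with a gain at vertices of odd degree that resembles the unmatched index estimates of \cite{SX}. From free probability we take the operator-valued Dyson equation \cite{HRS} and an argument of Mai, Speicher \& Yin \cite{MSY} for the rank of a linear pencil.

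\subsection{Main results, novelty and outline}
Let $P$ and $\tilde P$ be two ensembles with the same second and fourth moments. If generic orbits have codimension $o(n^2)$, then (see Theorem~\ref{thm:four})
\[
\sup_{A\ \mathrm{invariant}}|P(A)-\tilde P(A)|\le C\,\frac{\log n}{\sqrt n}.
\]
The third moments need not agree. Without any condition on the fourth moments, $P$ is approximated on invariant events by $\Lambda(\zeta)\,d\gamma$ (see Theorem~\ref{thm:ratio}). Here $\gamma$ is the Gaussian ensemble, $\zeta$ is a vector of polynomials of degree at most four, and $\Lambda$ is an explicit ratio of Gaussian densities.

\subsubsection*{Novelty}
To our knowledge, no general criterion for universality in total variation was previously available, and the conclusion is new for complex symmetric, self-dual and elliptic matrices. The four moment theorems cited above are stated for smooth observables of boundedly many eigenvalues. Ours holds for all measurable invariants, at the price of assuming a smooth density. The group enters only through the dimension of its orbits. This is made possible by a uniqueness theorem on the full Fock space (Lemma~\ref{lem:unique}), which takes the place of any estimate on small singular values.

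\subsubsection*{Organisation of the article}
Section~\ref{sec:est} states the comparison theorems and derives them from estimates on diagrams. Section~\ref{sec:app} applies them to symmetry classes, quivers and real eigenvalues, and Section~\ref{sec:disc} discusses what remains open. Appendix~\ref{app:fock} contains the argument on Fock space, Appendix~\ref{app:diag} the proofs of the estimates on diagrams, and Appendix~\ref{app:aux} the remaining auxiliary results.

\section{Quantitative estimates}\label{sec:est}
Fix a real Euclidean space $V$ of dimension $d$ and an orthogonal involution $\sigma$ of $V$. Let $e_1,\dots,e_d$ be an orthonormal basis of eigenvectors of $\sigma$, write $x^i=\av{e_i,x}$, and let $I_0$ be the orthogonal projection onto $V_0=\ker(\sigma-1)$. For $W\in V^{n\times n}$ put $W^\dagger_{ab}=\sigma W_{ba}$. Our state space is
\[
\X_n=\{X=(x_{ab})\in V^{n\times n}: X^\dagger=X\}.
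\]
Thus $X$ is a tuple of real symmetric and antisymmetric matrices $X^1,\dots,X^d$. A matrix $M$ without symmetry is encoded by $x_{ab}=(M_{ab},M_{ba})$, with $\sigma$ the swap.

\begin{assume}\label{ass:law}
The law $P$ of $X$ satisfies
\begin{enumerate}
\item (Independence) The $x_{ab}$, $a\le b$, are independent. They have a density $f=f\circ\sigma$ on $V$ for $a<b$, and a density $f_0$ on $V_0$ for $a=b$. Neither depends on $n$.
\item (Normalisation) Both densities are centred, and $f$ has identity covariance.
\item (Regularity) The function $\log f$ is smooth, all its derivatives grow at most polynomially, and $x\cdot\nabla\log f(x)\le-c|x|$ outside a compact set, for some $c>0$. The same holds for $f_0$.
\end{enumerate}
\end{assume}
The normalisation of the covariance only fixes the scalar product on $V$. The regularity condition holds, for instance, for any compactly supported law convolved with a Gaussian of arbitrarily small variance. We write $\kappa=(\kappa_{ijkl})$ for the fourth cumulant tensor of $f$ and $\Sigma$ for the covariance of $f_0$. The \emph{Gaussian ensemble} $\gamma$ is the one with $f=\N(0,I)$ and $f_0=\N(0,2I_0)$.

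Next we describe the symmetries. For $\theta=(S,S',t)\in\mathrm{End}(V)^2\times V$ and $K\in\R^{n\times n}$, define an affine vector field on $\X_n$ by
\begin{equation}\label{eq:field}
\xi_{\theta,K}(X)=W+W^\dagger,\qquad W_{ab}=\sum_c\big(K_{ac}\,Sx_{cb}+K_{ca}\,S'x_{cb}\big)+\sqrt n\,K_{ab}\,t .
\end{equation}
The triple $(1,-1,0)$ generates the rotations $X\mapsto OXO^T$. Fix a linear space $\Theta$ of triples, independent of $n$, that contains $(1,-1,0)$. With $\theta^*=(S',S,\sigma t)$ we have $\xi_{\theta^*,K^T}=\xi_{\theta,K}$, so we may and do assume that $\Theta^*=\Theta$. A measurable function or event is called \emph{invariant} if it is preserved by $O(n)$ and by the flows of all $\xi_{\theta,K}$ with $\theta\in\Theta$.

\begin{assume}\label{ass:dim}
The minimum over $X\in\X_n$ of the codimension of $\mathrm{span}\{\xi_{\theta,K}(X):\theta\in\Theta,\ K\in\R^{n\times n}\}$ in $\X_n$ is $o(n^2)$.
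\end{assume}

\subsection{Comparison in total variation}
We begin with ensembles whose moments match.

\begin{thm}\label{thm:four}
Let Assumption~\ref{ass:dim} hold, and let $P$ and $\tilde P$ satisfy Assumption~\ref{ass:law} with the same $\kappa$ and $\Sigma$. Then there is a constant $C$ such that, for all $n\ge2$ and all invariant events $A$,
\[
|P(A)-\tilde P(A)|\le Cn^{-1/2}\log n .
\]
\end{thm}

To treat general $\kappa$ and $\Sigma$, let $\mathcal S$ be the space of symmetric $d\times d$ matrices commuting with $\sigma$, with the Frobenius product. The tensor $\kappa$ acts on $\mathcal S$ by $(\kappa H)_{ij}=\sum_{k,l}\kappa_{ijkl}H_{kl}$. The operator $I+\kappa/2$ is positive definite, because its quadratic form is $\frac12\mathrm{Var}_f\av{x,Hx}$. Define $\zeta=(\zeta_1,\zeta_2,\zeta_4)\in V_0\times\mathcal S\times\R$ by
\[
\zeta_1=\frac1{\sqrt{2n}}\sum_a x_{aa},\quad
\zeta_2=\frac1{2n}\sum_{a\ne b}(x_{ab}\otimes x_{ab}-I),\quad
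\zeta_4=\frac1{8n^2}\sum_{\substack{a,a',b,b'\\ \mathrm{distinct}}}\kappa(x_{ab},x_{a'b},x_{a'b'},x_{ab'}).
\]
Under $\gamma$, the law of $\zeta$ converges to $\N(0,I_0)\otimes\N(0,I)\otimes\N(0,\varsigma^2)$, where $\varsigma^2=\lim_n\E_\gamma\zeta_4^2$ (see Lemma~\ref{lem:wick}). Let $\Lambda$ be the continuous density, with respect to this limit, of
\begin{equation}\label{eq:Lambda}
\N(0,\Sigma/2)\otimes\N(\Sigma/2-I_0,\ I+\kappa/2)\otimes\N(\varsigma^2,\varsigma^2).
\end{equation}
The last factor of $\Lambda$ is understood to be $\exp(\zeta_4-\varsigma^2/2)$, also when $\varsigma=0$.

\begin{thm}\label{thm:ratio}
Under Assumptions~\ref{ass:law} and~\ref{ass:dim},
\[
\lim_{L\to\infty}\ \limsup_{n\to\infty}\ \sup_{A\ \mathrm{invariant}}\big|P(A)-\E_\gamma[\mathbf 1_A\min\{\Lambda(\zeta),L\}]\big|=0 .
\]
In particular, invariant events $A_n$ satisfy $P(A_n)\to0$ if and only if $\gamma(A_n)\to0$.
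\end{thm}
Both theorems are proved in Section~\ref{sec:proof}.

\begin{remark}[Transfer of Gaussian results]
Every invariant statistic that is tight under $\gamma$, or converges in probability to a constant, has the same property under $P$. Limit laws carry over whenever $\kappa=0$ and $\Sigma=2I_0$. They carry over for all $\kappa$ and $\Sigma$ if the statistic is asymptotically independent of $\zeta$ under $\gamma$.
\end{remark}

The next result, proved in Appendix~\ref{app:aux}, shows that Assumption~\ref{ass:dim} cannot be dropped.

\begin{prop}\label{prop:fail}
Let $d\ge2$ and $m\ge2$. There are an ensemble $P$ satisfying Assumption~\ref{ass:law}, whose entries have the same moments as under $\gamma$ up to order $m$, and $O(n)$-invariant events $A_n$ with $P(A_n)\to1$ and $\gamma(A_n)\to0$.
\end{prop}

\subsection{Estimates for diagrams}
From now on Assumptions~\ref{ass:law} and~\ref{ass:dim} are in force, $\rho$ is the density of $P$, and $F$ is an invariant function with $|F|\le1$. Constants never depend on $n$ or $F$. They are also uniform when $f$ and $f_0$ range over the mixtures of two fixed choices.

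\subsubsection{Preliminaries}
Let $\U$ be the space of smooth functions on $V$ that grow at most polynomially together with all their derivatives. A subset of $\U$ is \emph{bounded} if these growth bounds are uniform. For $v\in V$ put
\[
\delta_vu=-\partial_v(uf)/f,\qquad g_v=\delta_v1,\qquad \varphi_v=g_v-\av{v,x}.
\]
An index $i$ in place of $v$ stands for $e_i$. We say that $u$ has \emph{order} $m$ if it is orthogonal in $L^2(f)$ to all polynomials of degree less than $m$. Since $\E[w\,\delta_vu]=\E[u\,\partial_vw]$, the operator $\delta_v$ raises the order by one, and $\varphi_v$ has order two. The same notions, and the next lemma, apply on $V_0$.

\begin{lemma}\label{lem:stein}
For $u\in\U$ and $M\ge1$ there are $c_\alpha\in\R$ and $r_\alpha\in\U$ such that
\[
u=\sum_{|\alpha|<M}c_\alpha\delta^\alpha1+\sum_{|\alpha|=M}\delta^\alpha r_\alpha .
\]
They remain bounded when $u$ does. If $u$ has order $m\ge1$, then $c_\alpha=0$ for $|\alpha|<m$. In particular $u=\sum_i\delta_iw_i$ with $w_i$ of order $m-1$.
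\end{lemma}
The proof is in Appendix~\ref{app:aux}. On $\X_n$, let $\partial^v_{ab}$ be the derivative in the direction $E_{ab}v+E_{ba}\sigma v$, where the $E_{ab}$ are the matrix units and $a=b$ is allowed. Put $\delta^v_{ab}U=-\partial^v_{ab}(U\rho)/\rho$.

A \emph{diagram} $\Gamma$ is a finite graph, with loops allowed but without multiple edges or isolated vertices. Each edge $ab$ carries an integer $m\ge1$, called its order, and a \emph{label} $u_{ab}(x_{ab})$, where $u_{ab}\in\U$ has order $m$. The \emph{degree} of a vertex is the sum of the orders of its edges, with loops counted twice. A \emph{leaf} is a vertex that meets exactly one edge, this edge not being a loop. We write $|\Gamma|$ for the number of vertices, and define the \emph{excess} by
\[
\ex(\Gamma)=\sum_a(\deg a-2)_+ .
\]
Place the vertices at distinct indices in $\{1,\dots,n\}$, let $U_\Gamma$ be the product of the labels, and set
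\[
[\Gamma]=\E[FU_\Gamma],\qquad \av\Gamma=n^{|\Gamma|/2}[\Gamma].
\]
These numbers do not depend on the placement, since $F$ and $P$ are invariant under permutations. We extend them linearly. The diagram $\delta^v_{ab}\Gamma$ is obtained by applying $\delta^v_{ab}$ to the label of $ab$, an absent edge having label $1$ and order $0$.

Let $Z_\Gamma$ be the average of $n^{|\Gamma|/2}U_\Gamma$ over all placements, so that $\av\Gamma=\E[FZ_\Gamma]$. Placements with different edge sets give orthogonal functions. For $|\Gamma|^2\le n$ there are at least $n^{|\Gamma|}/2$ placements, and therefore
\begin{equation}\label{eq:bessel}
|\av\Gamma|\le\|Z_\Gamma\|_2\le(2|\mathrm{Aut}\,\Gamma|)^{1/2}\prod_{ab}\|u_{ab}\|_2 ,
\end{equation}
where $\mathrm{Aut}\,\Gamma$ is the automorphism group of the underlying graph.

A \emph{multigraph} $H$ may have multiple edges and loops, each oriented and carrying a vector in $V$. Let $\partial_H$ be the product of the operators $-\partial^v_{ab}$ over its edges. Then $\partial_H\rho/\rho$ is the product of the labels of a diagram whose orders are the multiplicities. We denote this diagram by $H$ too, so that $[H]=\int F\,\partial_H\rho$. Let $e(H)$ be the number of edges of $H$, with multiplicity, and $o(H)$ the number of vertices of odd degree.

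\subsubsection{Approximation by tangent fields}
The only consequence of Assumption~\ref{ass:dim} that we need is an approximation property on the full Fock space $\F=\bigoplus_{j\ge0}V^{\otimes j}$. Denote the vacuum by $\Omega$, let $\ell(v)A=v\otimes A$, and put $s_i=\ell(\sigma e_i)+\ell(e_i)^*$. Define $\D:\F\otimes\F\otimes\Theta\to\F\otimes\F\otimes V$ by
\begin{equation}\label{eq:D}
\D(A\otimes B\otimes\theta)=\sum_iA\otimes s_iB\otimes Se_i+\sum_is_iA\otimes B\otimes\sigma S'e_i+A\otimes B\otimes t .
\end{equation}
This is the large $n$ limit of the differential of the action. The Gaussian divergence corresponds to the unbounded operator
\[
\mu(A\otimes B\otimes v)=\sigma v_j\otimes\dots\otimes\sigma v_1\otimes v\otimes B\in\F,\qquad A=v_1\otimes\dots\otimes v_j .
\]
A vector is \emph{finite} if it involves only finitely many tensor powers.

\begin{prop}\label{prop:core}
For every $\vep>0$ and every $i$ there is a finite vector $k_i$ such that $R_i=\Omega\otimes\Omega\otimes e_i-\D k_i$ is orthogonal to $\Omega\otimes\Omega\otimes V$ and satisfies $\|R_i\|+\|\mu R_i\|\le\vep$.
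\end{prop}
The proof is given in Appendix~\ref{app:fock}. It provides no rate, and none is needed, since we will use a single value of $\vep$ a logarithmic number of times.

\subsubsection{Decay of diagrams}
The first estimate improves \eqref{eq:bessel} by an arbitrary power of $n$ once the excess is large.

\begin{prop}\label{prop:excess}
If $\ex(\Gamma)\ge4k$, then $|\av\Gamma|\le Cn^{-k/2}$. The constant depends on $k$, on the graph and its orders, and on a bounded set containing the labels.
\end{prop}

The second estimate gives the precise powers that we need for multigraphs. Fix a vertex $a$ of $H$ and a half-edge at $a$. A \emph{splitting} moves this half-edge and one other half-edge from $a$ to a new vertex.

\begin{prop}\label{prop:sharp}
Every multigraph satisfies $|[H]|\le C_Hn^{-(e(H)+o(H))/2}$. If $\deg a\ne2$, then
\begin{equation}\label{eq:split}
[H]=\sum_{\mathrm{splittings}\ H^s}[H^s]+O\big(n^{-(e(H)+o(H)+1)/2}\big).
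\end{equation}
\end{prop}
Both propositions are proved in Appendix~\ref{app:diag}. Repeated splitting leads to multigraphs in which all degrees equal two, that is, to disjoint unions of cycles. For these we use the following standard fact (cf.\ \cite{Janson}), whose proof is recalled in Appendix~\ref{app:aux}.

\begin{lemma}\label{lem:wick}
Under $\gamma$, the variables $Z_C$ indexed by cycles $C$ converge jointly in law to a centred Gaussian family. If $H$ is the disjoint union of the cycles $C_1,\dots,C_r$, then $Z_H-{:}Z_{C_1}\cdots Z_{C_r}{:}\to0$ in $L^2$, the Wick product being formed with the limiting covariance.
\end{lemma}

\subsection{Proof of the comparison theorems}\label{sec:proof}
Let $P,\tilde P$ satisfy Assumption~\ref{ass:law}. For $s\in[0,1]$ let $\rho_s$ be the density of the ensemble with entry densities $f_s=(1-s)f+s\tilde f$ and $(1-s)f_0+s\tilde f_0$. With $\kappa'=\tilde\kappa-\kappa$ and $\Sigma'=\tilde\Sigma-\Sigma$, and summing over $i,j,k,l$, define
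\[
\K=\frac1{24}\sum_{a<b}\kappa'_{ijkl}\,\partial^i_{ab}\partial^j_{ab}\partial^k_{ab}\partial^l_{ab}+\frac18\sum_a\Sigma'_{ij}\,\partial^i_{aa}\partial^j_{aa},\qquad m_r(s)=\int F\,\K^r\rho_s .
\]
Let $C^i$ be a loop, $C^{ij}$ a double edge $ab,ab$, and $C^{ijkl}$ the cycle $ab,a'b,a'b',ab'$, carrying the indicated basis vectors. Writing disjoint unions as products, set
\[
Q=\kappa'_{ijkl}\Big(\frac1{16}C^{ij}C^{kl}+\frac18C^{ijkl}\Big)+\Sigma'_{ij}\Big(\frac18C^iC^j+\frac14C^{ij}\Big).
\]

\begin{lemma}\label{lem:hier}
For each $r\ge0$, uniformly in $s\in[0,1]$,
\begin{equation}\label{eq:hier}
m_r(s)=m_r(0)+\int_0^sm_{r+1}(s')\,ds'+O(n^{-1/2}\log n),\qquad m_r(s)=\av{Q^r}+O(n^{-1/2}),
\end{equation}
where $\av{Q^r}$ is computed under $\rho_s$. Moreover $|\av{Q^r}|\le C^{r+1}r!$ for $n\ge16r^2$, with $C$ independent of $r$.
\end{lemma}
\begin{proof}
Expanding $\K^r$ gives finitely many multigraphs $H$, each placed in $O(n^{|H|})$ ways. By Proposition~\ref{prop:sharp}, $H$ contributes $O(n^{\chi(H)})$, where
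\begin{equation}\label{eq:chi}
\chi(H)=|H|-\frac{e(H)+o(H)}2=\sum_a\Big(1-\frac{\deg a}4-\frac12\mathbf 1_{\{\deg a\ \mathrm{odd}\}}\Big)\in\tfrac12\mathbb Z .
\end{equation}
Suppose that all degrees are at least three. Then $\chi(H)=0$ if they all equal four, and $\chi(H)\le-1/2$ otherwise. Hence, up to $O(n^{-1/2})$, only disjoint unions of quadruple edges and double loops contribute to $m_r$. We apply \eqref{eq:split} at each of their vertices. A quadruple edge gives three pairs of double edges and six cycles of length four. A double loop gives one pair of loops and two double edges. This proves the second formula in \eqref{eq:hier}. The expansion of $Q^r$ has at most $C^r$ terms, each with at most $2r$ components of at most four vertices. The bound on $\av{Q^r}$ thus follows from \eqref{eq:bessel} and $|\mathrm{Aut}|\le8^{2r}(2r)!$.

For the first formula let $u=(\tilde f-f)/f_s$, and define $u_0$ likewise, so that
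\[
\partial_s\rho_s=\Big(\sum_{a<b}u(x_{ab})+\sum_au_0(x_{aa})\Big)\rho_s .
\]
With $\pi=s\tilde f/f_s\in[0,1]$ we have $s(1-s)u=\pi-s$ and $\nabla\pi=\pi(1-\pi)\nabla\log(\tilde f/f)$. So $s(1-s)u$ is bounded in $\U$, and the same holds for $u_0$. The functions $u$ and $u_0$ have orders three and two, and we expand them by Lemma~\ref{lem:stein}. Testing against monomials, and using that the densities are centred, shows that the terms of $u$ with $|\alpha|=4$ and those of $u_0$ with $|\alpha|=2$ add up to $\K\rho_s$. (Note that $\partial^i_{aa}$ differentiates in the direction $2e_i$ when $e_i\in V_0$.) These terms contribute $m_{r+1}$ to $m_r'$.

Every other term $\delta^\alpha1$, combined with $\K^r$, gives multigraphs whose degrees are at least three and not all equal to four. For these \eqref{eq:chi} gives $\chi\le-1/2$. The remainders give diagrams with at most $2r+2$ vertices and excess at least $2M-4$, which are negligible for large $M$ by Proposition~\ref{prop:excess}. Therefore
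\[
|m_r'(s)-m_{r+1}(s)|\le\frac{C_r}{\sqrt n\,s(1-s)} .
\]
Within distance $n^{-2r-3}$ of the endpoints we use instead the trivial bound $C_rn^{2r+2}$. Integration completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Here $\K=0$, so the claim is \eqref{eq:hier} with $r=0$, $s=1$ and $F=\mathbf 1_A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ratio}]
We interpolate from $\gamma$ at $s=0$ to $P$ at $s=1$, with $F=\mathbf 1_{A_n}$ for any sequence of invariant events. By Lemma~\ref{lem:hier} and the Arzel\`a--Ascoli theorem, every subsequence has a further subsequence along which each $m_r$ converges uniformly to some $\bar m_r$. The limits satisfy $\bar m_r'=\bar m_{r+1}$ and $|\bar m_r|\le C^{r+1}r!$. Hence $\bar m_0$ is real analytic on $[0,1]$.

We may also assume that under $\gamma$ the pair $(F,\zeta)$ converges in law to some $(\bar F,\bar\zeta)$. Lemma~\ref{lem:wick} and the definition of $Q$ then give $\bar m_r(0)=\E[\bar F\,{:}\bar Q^r{:}]$, where
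\[
\bar Q=\tfrac14\av{\bar\zeta_2,\kappa\bar\zeta_2}+\bar\zeta_4+\tfrac14\av{\bar\zeta_1,\Sigma'\bar\zeta_1}+\tfrac12\av{\Sigma',\bar\zeta_2},\qquad\Sigma'=\Sigma-2I_0 .
\]
Let $\Lambda_s$ be the density, with respect to the law of $\bar\zeta$, of
\[
\N(0,I_0+s\Sigma'/2)\otimes\N(s\Sigma'/2,\ I+s\kappa/2)\otimes\N(s\varsigma^2,\varsigma^2).
\]
Comparing moment generating functions shows that $\partial_s^r\Lambda_s(\bar\zeta)|_{s=0}={:}\bar Q^r{:}$. The first two covariances are positive definite for all $s\in[0,1]$, so $s\mapsto\E[\bar F\Lambda_s(\bar\zeta)]$ is analytic there. It has the same Taylor series at zero as $\bar m_0$. Consequently $P(A_n)\to\bar m_0(1)=\E[\bar F\Lambda(\bar\zeta)]$ along the subsequence.

It follows that the upper limit in the theorem is at most $\E(\Lambda(\bar\zeta)-L)_+$, which tends to zero as $L\to\infty$. Mutual contiguity follows because $\Lambda(\bar\zeta)>0$.
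\end{proof}

\section{Symmetry classes and quivers}\label{sec:app}
We now verify Assumption~\ref{ass:dim} in examples. Fix $k$, and regard a complex $kn\times kn$ matrix $M$ as an $n\times n$ array of $k\times k$ blocks. Let $\mathfrak p_n$ be the space of those $M$ for which every pair $x_{ab}=(M_{ab},M_{ba})$ lies in a given real subspace $V$ that is stable under the swap $\sigma$. Then $\mathfrak p_n$ is a copy of $\X_n$. Consider vector fields
\begin{equation}\label{eq:block}
M\mapsto(K\otimes\alpha+K^T\otimes\beta)M+M(K\otimes\alpha'+K^T\otimes\beta'),\qquad K\in\R^{n\times n},
\end{equation}
that are tangent to $\mathfrak p_n$ for all $n$. They are of the form \eqref{eq:field}, with $S(y,z)=(\alpha y,z\beta')$, $S'(y,z)=(\beta y,z\alpha')$ and $t=0$. If they act instead on the deformed matrix $M+\sqrt n\,I\otimes m$, where $I\otimes m\in\mathfrak p_n$, then $t=(S+\sigma S')(m,m)$ and the codimension is unchanged.

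\subsection{The 38 symmetry classes}
Each class in \cite{BL,KSUS} is described by commuting involutions $\iota_j$ of the real Lie algebra $\mathfrak{gl}_{kn}(\mathbb C)$. Each $\iota_j$ maps $M$ to $UMU^{-1}$, $U\bar MU^{-1}$, $-UM^TU^{-1}$ or $-UM^*U^{-1}$, for some unitary $U=I\otimes u$. The class is the joint eigenspace $\mathfrak p_n=\{M:\iota_jM=\pm M\}$ for prescribed signs.

\begin{cor}\label{cor:classes}
Let $M\in\mathfrak p_n$ satisfy Assumption~\ref{ass:law}, and let $I\otimes m\in\mathfrak p_n$. Then the conclusions of Theorems~\ref{thm:four} and~\ref{thm:ratio} hold for all events determined by the eigenvalues of $M+\sqrt n\,I\otimes m$.
\end{cor}
\begin{proof}
Let $\mathfrak k_n$ be the subalgebra fixed by all $\iota_j$. It contains $\mathfrak o(n)\otimes I$ and is spanned by the projections of the matrices $K\otimes\alpha$. So it acts on $\mathfrak p_n$ by commutators of the form \eqref{eq:block}, whose flows preserve the spectrum. Either $\mathfrak p_n=\mathfrak k_n$ is a reductive algebra, or $\mathfrak k_n\oplus\mathfrak p_n$ is a reductive symmetric pair. In both cases the codimension of a generic orbit is the dimension of a maximal abelian subspace of semisimple elements in the complexification of $\mathfrak p_n$ \cite{KR}. This is at most $2kn$.
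\end{proof}
Complex symmetric and self-dual matrices are special cases. The covariance of $(M_{ab},M_{ba})$ is arbitrary, so real, complex and quaternion elliptic matrices are covered as well.

\subsection{Tame quivers}
A representation of a quiver assigns a vector space to each vertex and a matrix to each arrow. Two representations are isomorphic if they differ by changes of basis at the vertices.

\begin{cor}\label{cor:quiver}
Fix a quiver of Dynkin or extended Dynkin type and positive integers $k_v$ at its vertices. Consider a random real or complex representation with dimensions $k_vn$ that satisfies Assumption~\ref{ass:law}. Then the conclusions of Theorems~\ref{thm:four} and~\ref{thm:ratio} hold for all events determined by its isomorphism class.
\end{cor}
\begin{proof}
Arrange the matrices as the diagonal blocks of one matrix, padded with zeros. Infinitesimal changes of basis then have the form \eqref{eq:block}. For these quivers, the indecomposable complex representations of each dimension form finitely many families with at most one parameter \cite{DF,Naz}. A representation has $O(n)$ indecomposable summands, so generic orbits have codimension $O(n)$. The generic rank of the differential of the action is the same over $\R$ and $\mathbb C$.
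\end{proof}
Examples are pencils $A-zB$ and configurations of four random subspaces.

\subsection{Real eigenvalues}
As an illustration, let $n$ be even and let $N_\R$ be the number of real eigenvalues in one of two models.
\begin{enumerate}
\item A real elliptic matrix, whose entries $M_{ab},M_{ba}$ ($a\neq b$) have variance one and correlation $\tau\in[0,1)$. Put $E_n=\sqrt{2n(1+\tau)/(\pi(1-\tau))}$.
\item A pencil $A-zB$ of real matrices with i.i.d.\ entries. Put $E_n=\sqrt{\pi n/2}$.
\end{enumerate}
For the Gaussian ensembles it is known that
\begin{equation}\label{eq:clt}
(N_\R-E_n)/\sqrt{E_n}\ \longrightarrow\ \N(0,2-\sqrt2)\quad\text{in law};
\end{equation}
see \cite{BKLL,BMS,For} for the first model and \cite{EKS,FM} for the second. Corollaries~\ref{cor:classes} and~\ref{cor:quiver} now give the following.

\begin{cor}
In both models, under Assumption~\ref{ass:law}, the sequence $n^{-1/4}(N_\R-E_n)$ is tight, and no centring makes it converge to zero in probability. If $\kappa=0$ and $\Sigma=2I_0$, then \eqref{eq:clt} holds.
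\end{cor}
For fixed $\tau$ and smooth entries this establishes, in probability, the universality expected in \cite{BKLL}, together with the order of the fluctuations.

\section{Discussion}\label{sec:disc}
We have shown that a count of dimensions suffices for universality of all invariants, and that on the invariants the entry distribution acts only through the finite-dimensional statistic $\zeta$. We close with three questions that our results leave open.

\emph{Local statistics with arbitrary fourth moments.} In every symmetry class, Theorem~\ref{thm:ratio} reduces the universality of a limit law to its asymptotic independence from $\zeta$ in the Gaussian ensemble. We expect this independence for local statistics but do not prove it. Nor do we identify the Gaussian limits conjectured in \cite{HKKU}.

\emph{Necessity of the dimension condition.} We conjecture that the conclusion of Proposition~\ref{prop:fail} holds, with invariant events, whenever the codimension is of order $n^2$. For quivers, universality for all dimension vectors would then be equivalent to finite or tame type. Our covering argument uses compactness of the group.

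\emph{Rough entries.} Some regularity is necessary, since discrete entries give a discrete law for the spectrum. We do not know whether a bounded density with sufficiently many moments is enough.

\appendix
\section{Proof of Proposition~\ref{prop:core}}\label{app:fock}
We complexify $\F$ and write $\ell_i=\ell(e_i)$. Multiplying each letter $e_i\notin V_0$ by $\sqrt{-1}$ defines a unitary operator that preserves the tensor powers and transforms every $s_i$ into a unimodular multiple of $\ell_i+\ell_i^*$. The latter operators form a free semicircular system, and $\Omega$ defines a faithful trace on the von Neumann algebra that they generate \cite{MS}.

Let $\B$ be a von Neumann algebra with a faithful normal tracial state $\tr$, acting on $L^2(\B)$. We study pencils
\[
Z=B\otimes1+\sum_iA_i\otimes s_i ,
\]
where $B$ and the $A_i$ are rectangular matrices over $\B$. In the next two proofs we absorb the phases into the $A_i$ and take $s_i=\ell_i+\ell_i^*$. Dimensions are von Neumann dimensions, with normalised traces on all tensor factors. We write $\mathcal E$ for the compression to the vacuum. The first lemma is the argument of \cite{MSY}, with coefficients in $\B$.

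\begin{lemma}\label{lem:rank}
Let $Z(Y)$ be obtained from $Z$ by replacing the $s_i$ by arbitrary square matrices $Y_i$. Then $\dim\ker Z\le\dim\ker Z(Y)$.
\end{lemma}
\begin{proof}
Let $\Pi$ project onto $\ker Z$, and let $\pi$ be the support of $\mathcal E(\Pi)$, so that $\Pi\le\pi\otimes1$. Let $\Pi'$ project onto $\ker(Z\pi)^*$, and let $\pi'$ be the support of $\mathcal E(\Pi')$. The right creation operator $A\mapsto A\otimes e_i$ has commutator $A_i\pi\otimes|\Omega\rangle\langle\Omega|$ with $Z\pi$. This commutator vanishes when multiplied by $\Pi'$ on the left and $\Pi$ on the right. Hence $\mathcal E(\Pi')A_i\mathcal E(\Pi)=0$, that is, $\pi'A_i\pi=0$. Now $\pi'Z\Pi=0$ also gives $\pi'B\pi=0$.

Thus $\pi'Z\pi=0$, and so $\Pi'=\pi'\otimes1$. By rank--nullity, $\dim\ker Z=\dim\pi-\dim(1-\pi')$. On the other hand, $Z(Y)$ maps the range of $\pi\otimes1$ into that of $(1-\pi')\otimes1$. Its kernel therefore has at least this dimension.
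\end{proof}

The second lemma says that injectivity persists for formal vectors that merely decay.

\begin{lemma}\label{lem:unique}
Suppose that $\ker Z=0$. Let $\psi=(\psi^{(j)})_{j\ge0}$ be a formal vector, where $\psi^{(j)}$ has entries in $L^2(\B)\otimes V^{\otimes j}$. If $Z\psi=0$ componentwise and $\|\psi^{(j)}\|\to0$, then $\psi^{(0)}=0$.
\end{lemma}
\begin{proof}
The square pencil $\left(\begin{smallmatrix}Z&-1\\0&Z^*\end{smallmatrix}\right)$ is injective and annihilates $(\psi,0)$. Replacing $\B$ by a matrix algebra over it, and viewing a vector as the first column of a matrix, we may therefore assume that $A_i,B\in\B$. Then $\ker Z^*=0$ by rank--nullity. For $0<r<1$ let
\[
Z_r=B+\sum_iA_i\otimes(r\ell_i+r^{-1}\ell_i^*).
\]
The vector $\psi_r=\sum_jr^j\psi^{(j)}$ lies in $\ker Z_r$, and $(1-r)\|\psi_r\|^2\to0$ as $r\to1$. The same weighting maps $\ker Z_r^*$ injectively into $\ker Z^*$, so $\ker Z_r^*=0$. We claim that the projection $\Pi_r$ onto $\ker Z_r$ satisfies
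\begin{equation}\label{eq:index}
\tr\mathcal E(\Pi_r)\le1-r^4 .
\end{equation}
This proves the lemma, because for every $b\in\B$
\[
|\av{\psi^{(0)},b}|=|\av{\psi_r,\Pi_r(b\otimes\Omega)}|\le\|b\|\,\|\psi_r\|\,(1-r^4)^{1/2}\longrightarrow0 .
\]

To prove \eqref{eq:index}, let $\eta>0$ and
\[
J=\begin{pmatrix}\eta&-Z_r^*\\Z_r&\eta\end{pmatrix}=J_0+\sum_i(a_i\ell_i-a_i^*\ell_i^*),\quad
J_0=\begin{pmatrix}\eta&-B^*\\B&\eta\end{pmatrix},\quad
a_i=\begin{pmatrix}0&-r^{-1}A_i^*\\rA_i&0\end{pmatrix}.
\]
Then $G=\mathcal E(J^{-1})=\left(\begin{smallmatrix}G_1&y^*\\-y&G_2\end{smallmatrix}\right)$ for some $y\in\B$, where $G_1=\mathcal E\,\eta(\eta^2+Z_r^*Z_r)^{-1}$ and $G_2=\mathcal E\,\eta(\eta^2+Z_rZ_r^*)^{-1}$. The compression of $J$ to $\Omega^\perp=\bigoplus_i\F\otimes e_i$ is a direct sum of copies of $J$. The Schur complement formula therefore gives the Dyson equation
\[
G^{-1}=J_0+\sum_ia_i^*Ga_i=\begin{pmatrix}\alpha_1&-\beta^*\\\beta&\alpha_2\end{pmatrix},
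\]
with $\alpha_1=\eta+r^2\sum A_i^*G_2A_i$, $\alpha_2=\eta+r^{-2}\sum A_iG_1A_i^*$ and $\beta=B-\sum A_iy^*A_i$. The diagonal blocks of $G^{-1}G=1$ read $\alpha_1G_1+\beta^*y=1=\beta y^*+\alpha_2G_2$. Taking real parts of traces we find $\tr(\alpha_1G_1)=\tr(\alpha_2G_2)$, that is,
\[
\eta\tr G_1-\eta\tr G_2=(r^{-2}-r^2)\sum_i\tr(A_iG_1A_i^*G_2)\le(1-r^4)\tr(\alpha_2G_2).
\]
The identity $\mathrm{Re}\,G=G(\mathrm{Re}\,G^{-1})G^*$ yields $G_2\ge G_2\alpha_2G_2$. Hence $\alpha_2^{1/2}G_2\alpha_2^{1/2}\le1$ and $\tr(\alpha_2G_2)\le1$. As $\eta\to0$ we have $\eta\tr G_1\to\tr\mathcal E(\Pi_r)$ and $\eta\tr G_2\to0$, which gives \eqref{eq:index}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
We first show that $\D^*$ is injective, and then conclude by duality.

\emph{Step 1.} Give $\Theta$ a scalar product for which $\theta\mapsto\theta^*$ is orthogonal, and let $\omega=\dim\ker\D^*$. Take $X\sim\gamma$, which almost surely attains the minimum in Assumption~\ref{ass:dim}. Let $\D_X:\R^{n\times n}\otimes\Theta\to V^{n\times n}$ be the operator \eqref{eq:D} with $s_i$ replaced by $Y_i=(X^i)^T/\sqrt n$ in both factors. From the definitions,
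\[
\xi_{\theta,K}(X)=\sqrt n\,(1+\dagger)\D_X(K\otimes\theta),\qquad\big(\D_X(K\otimes\theta)\big)^\dagger=\D_X(K^T\otimes\theta^*).
\]
So the projection $\Pi_X$ onto $\ker\D_X^*$ commutes with $\dagger$, and the codimension in Assumption~\ref{ass:dim} equals $\frac12\Tr(1+\dagger)\Pi_X$. Applying Lemma~\ref{lem:rank} to each tensor factor in turn gives $\Tr\Pi_X\ge\omega n^2$.

By asymptotic freeness of Gaussian matrices \cite{MS}, the normalised traces of polynomials in the $Y_i$ converge almost surely to the vacuum expectations of the same polynomials in the $s_i$, and the norms $\|Y_i\|$ stay bounded. Given $\eta>0$, choose a continuous $\phi\ge0$ with $\phi(0)=1$ such that $\phi(\D\D^*)$ has trace less than $\omega+\eta$. Then $\Phi=\phi(\D_X\D_X^*)\ge\Pi_X$, and $\Tr(\Phi-\Pi_X)\le\eta n^2$ for large $n$. Furthermore $\Tr(\dagger\Phi)=o(n^2)$. Indeed, $\dagger$ exchanges the two tensor factors, so this trace is $O(n)$ for polynomial $\phi$, and we can approximate uniformly. The codimension is therefore at least $\frac12(\omega-\eta-o(1))n^2$. Assumption~\ref{ass:dim} forces $\omega=0$.

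\emph{Step 2.} Suppose that $(\psi_0,h)\in(\F\otimes\F\otimes V)\oplus\F$ is orthogonal to $(\D k,\mu\D k)$ for all finite $k$. Then the formal vector $\psi=\psi_0+\mu^*h$ satisfies $\D^*\psi=0$. We grade $\psi$ by the first tensor factor. Since $\mu$ maps $V^{\otimes j}\otimes\F\otimes V$ isometrically onto $\bigoplus_{l>j}V^{\otimes l}$, we have $\|\psi^{(j)}\|\to0$. Lemma~\ref{lem:unique}, with $\B$ generated by the $s_i$ in the second factor, gives $\psi^{(0)}=0$.

Hence $(\Omega\otimes\Omega\otimes e_i,e_i)$ lies in the closure of the set of pairs $(\D k,\mu\D k)$. This gives finite $k_i$ with $\|R_i\|+\|\mu R_i\|$ arbitrarily small. The components of the $\D k_i$ in $\Omega\otimes\Omega\otimes V$ form a $d\times d$ matrix close to the identity. Applying its inverse to $(k_1,\dots,k_d)$ achieves the required orthogonality.
\end{proof}

\section{Proofs for the estimates on diagrams}\label{app:diag}
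Invariance implies that $\int F\,\mathrm{div}(\phi\,\xi_{\theta,K})=0$ for every Schwartz function $\phi$. We first translate this into a relation between diagrams.

Let $p\ne q$ be vertices of $\Gamma$, and let $\theta=(S,S',t)\in\Theta$. Let $\Gamma^+$ be the combination of diagrams obtained by joining a new vertex $c$ to $p$ and $q$, with labels of order one given by
\[
\sum_i\big(g_{Se_i}(x_{pc})\,x^i_{qc}+x^i_{pc}\,g_{S'e_i}(x_{qc})\big).
\]
If $q$ is a leaf with neighbour $c$ and label $u(x_{qc})$, let $\Gamma^q$ be obtained by deleting $q$ and applying $\delta^{Sv}_{pc}$, where $v=\E[xu(x)]$. Otherwise put $\Gamma^q=0$. Define $\Gamma^p$ in the same way, exchanging $p$ with $q$ and $S$ with $S'$.

\begin{lemma}\label{lem:SD}
We have
\begin{equation}\label{eq:SD}
\av{\Gamma^++\Gamma^q+\Gamma^p+\delta^t_{pq}\Gamma}=\sum_{c\in\Gamma}\big(n^{-1}\av{\Gamma^+}-n^{-1/2}\av{\Gamma_c}\big).
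\end{equation}
Here $\Gamma_c$ is a combination of at most $4d$ diagrams on the vertices of $\Gamma$. Each differs from $\Gamma$ only on the edges $pc$ and $qc$, and has excess at least $\ex(\Gamma)-2$. The new labels and the coefficients are bounded in terms of the old labels of these two edges.
\end{lemma}
\begin{proof}
Taking $K=E_{pq}$ and $\phi=U_\Gamma\rho$ gives
\[
\sum_{c=1}^n\sum_i\E\Big[F\Big(\delta^{Se_i}_{pc}(x^i_{qc}U_\Gamma)+\delta^{S'e_i}_{qc}(x^i_{pc}U_\Gamma)\Big)\Big]+\sqrt n\,\E[F\delta^t_{pq}U_\Gamma]=0 .
\]
The indices $c$ outside $\Gamma$ contribute $(n-|\Gamma|)[\Gamma^+]$. For $c\in\Gamma$ consider the first summand, the second being symmetric. Split the product of $x^i_{qc}$ with the label of $qc$ into its centred part and its mean. The mean corresponds to deleting the edge, and it vanishes unless the edge has order one. In either case the order drops by at most one. After applying $\delta_{pc}$, the edge $pc$ carries a centred label. So only $q$ can become isolated, and this happens precisely in the term $\Gamma^q$. All other terms keep the vertex set of $\Gamma$ and make up $\Gamma_c$. Multiplying by $n^{(|\Gamma|-1)/2}$ gives \eqref{eq:SD}.
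\end{proof}
We refer to the right hand side of \eqref{eq:SD} as its \emph{error terms}.

\begin{proof}[Proof of Proposition~\ref{prop:excess}]
The proof has four steps. We first use Proposition~\ref{prop:core} to replace a derivative by a small combination of paths. We then combine this with a rotation to obtain an operation that can be repeated. Finally we bound the resulting diagrams and sum over the iteration. Throughout, $C_0,C_1\ge1$ may depend on $k$ and on the initial diagram but not on $\vep$, whereas $C$ may also depend on $\vep$.

\emph{Step 1.} Let $\Gamma$ be any diagram with an edge $ab$, $a\ne b$, such that neither $a$ nor $b$ is a leaf. For $A=v_1\otimes\dots\otimes v_j$ attach a new path $p=c_0,c_1,\dots,c_j=a$ with labels $\av{v_l,x_{c_{l-1}c_l}}$; for $A=\Omega$ put $p=a$. In the same way attach a path from $q$ to $b$ according to $B$. Denote by $\Gamma(A\otimes B\otimes v)$ the result of applying $\delta^v_{pq}$ to this enlarged diagram, and extend linearly.

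Apply Lemma~\ref{lem:SD} to the enlarged diagram. Since $x^i_{qc}=\av{\sigma e_i,x_{cq}}$, the term $\Gamma^+$ is the contribution of the creation operators in \eqref{eq:D}. The terms $\Gamma^q$ and $\Gamma^p$ are the contributions of the annihilation operators. They vanish for an empty word because $a$ and $b$ are not leaves. Thus the left hand side of \eqref{eq:SD} is $\av{\Gamma(\D(A\otimes B\otimes\theta))}$. Expanding the vector $k_i$ of Proposition~\ref{prop:core} in a fixed basis, we arrive at
\begin{equation}\label{eq:bridge}
\av{\delta^i_{ab}\Gamma}=\av{\Gamma(R_i)}+\text{error terms}.
\end{equation}

The combination $\Gamma(R_i)$ arises from $\Gamma$ by joining $a$ to $b$ through a fixed finite combination $h_i$ of new paths of length at least two, whose edges have order one. We call $h_i$ a \emph{bridge}. Its part of length $l$ is a function $h_i^{(l)}$ of $l$ entries, and we put $\|h_i\|^2=\sum_l\|h_i^{(l)}\|_2^2$. Every path has one label $g_v=\av{v,x}+\varphi_v$, all other labels being linear. The purely linear part of $h_i$ has norm $\|\mu R_i\|$. Terms with $\varphi$ in different positions are orthogonal, since $\varphi_v$ has order two. Hence
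\begin{equation}\label{eq:small}
\|h_i\|\le\|\mu R_i\|+C_0\|R_i\|\le C_0\vep .
\end{equation}

\emph{Step 2.} A \emph{state} consists of a labelled graph, called the skeleton, and of bridges joining distinct pairs of its vertices. Expanding the bridges turns it into a combination of diagrams. These all have the same excess, and the same degrees at the skeleton vertices. Suppose that a vertex $a$ of degree at least three and a skeleton edge $ab$ are marked, where $b=a$ is allowed. We perform the following operation.

Write the label of $ab$ as $\sum_i\delta_iw_i$ by Lemma~\ref{lem:stein}. If $w_i$ has order zero, split it into its mean and its centred part. The state becomes a combination of terms $\delta^i_{ab}\Gamma_0$, where the order of $ab$ in $\Gamma_0$ is lower by one. Let $\Gamma_1$ be $\Gamma_0$ with a new leaf $q$ attached to $b$ by the label $x^i_{qb}$. Apply Lemma~\ref{lem:SD} to $\Gamma_1$ with $p=a$ and $\theta=(1,-1,0)$. Then $\Gamma_1^q=\delta^i_{ab}\Gamma_0$. Moreover $\Gamma_1^p=0$: the vertex $a$ has degree at least two in $\Gamma_1$, so if it is a leaf, its label is orthogonal to $x$. Therefore
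\[
\av{\delta^i_{ab}\Gamma_0}=-\av{\Gamma_1^+}+\text{error terms}.
\]
In $\Gamma_1^+$ the linear parts of the $g_l$ cancel, and the two edges at the new vertex $c$ carry
\[
\sum_l\big(\varphi_l(x_{ac})\,x^l_{qc}-x^l_{ac}\,\varphi_l(x_{qc})\big).
\]
Write $\varphi_l=\sum_{l'}\delta_{l'}w_{ll'}$ with $w_{ll'}$ of order one. None of $a,c,q$ is a leaf, so \eqref{eq:bridge} replaces the label $\varphi_l$ by the label $w_{ll'}$ together with the bridge $h_{l'}$. The vertex $c$ now has degree three. We mark it, together with its edge labelled $x^l$. The resulting states are the \emph{regular successors}. They have two more skeleton vertices and one more bridge. Their excess is at least that of the original state, because $a$ and $b$ have recovered the degree that they lost.

The error terms are sums over the vertices $c$ in \eqref{eq:SD}. If $c$ lies inside a bridge, we expand this bridge and add its path to the skeleton. The other bridges are not affected, so each term is again a state. Its excess is at least that of the original state minus four: two are lost by lowering the order of $ab$, and two in Lemma~\ref{lem:SD}. If the excess is positive, we choose a vertex of degree at least three, expand the bridges ending there, and mark it together with one of its edges. These states are the \emph{exceptional successors}.

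\emph{Step 3.} Start from the given diagram, with any admissible marking. Since $\ex(\Gamma)\ge4k$, we can repeat the operation until $k$ exceptional successors have been taken. Consider a state reached through $j$ regular and at most $k$ exceptional successors. It has the following properties.
\begin{enumerate}
\item[(a)] The skeleton has at most $2j+C$ vertices, $3j+C$ edges and $C$ connected components. The number of bridges lies between $j-C$ and $j$. Indeed, a regular step joins $a$ to $b$ by a skeleton path, and an exceptional step makes at most $C$ changes.
\item[(b)] Each vertex meets at most $C_0$ edges and bridges. Indeed, in a run of regular steps a vertex occurs at most three times as one of $a,b,c,q$, and any step adds only an absolutely bounded number of edges at a vertex.
\item[(c)] The skeleton labels lie in a bounded set independent of $j$ and $\vep$. Indeed, after the first step of a run the marked label is a coordinate $x^l$, so the new labels come from a fixed finite list. The same is true of the labels on attached paths. Only $O(k+1)$ further operations are applied to any label.
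\end{enumerate}
In particular, the absolute values of the coefficients add up to at most $C_0$ for the regular successors, and to at most $C(1+j)n^{-1/2}$ for the exceptional ones.

Let $J=\lceil(\log n)^2\rceil$. For $j\le J$ and large $n$, we claim that such a state $\Gamma'$ satisfies
\begin{equation}\label{eq:state}
|\av{\Gamma'}|\le C(1+j)^C(C_1\vep)^j .
\end{equation}
We argue as for \eqref{eq:bessel}. The function $Z_{\Gamma'}$ is a sum over the lengths of the bridges and the placements of all vertices, and terms with different edge sets are orthogonal. If each edge set occurs at most $N$ times, then
\[
\|Z_{\Gamma'}\|_2^2\le2N\prod_{\text{skeleton}}\|u_{ab}\|_2^2\prod_{\text{bridges}}\|h_i\|^2 .
\]
Given the edge set, there are at most $C(1+j)^C$ ways to place one vertex from each component of the skeleton. By (a) and (b), there are at most $C_0^{2j+C}$ ways to place the others, following skeleton edges. The remaining edges form paths whose endpoints identify the bridges, so there is no further choice. Together with (c) and \eqref{eq:small}, this proves \eqref{eq:state}.

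\emph{Step 4.} Fix $\vep=(2C_0C_1)^{-1}$. Let $y(j,l)$ be the supremum of $C_0^j|\av{\Gamma'}|$ over the states reached through $j$ regular and $l$ exceptional successors. By \eqref{eq:state}, $y(j,l)\le C(1+j)^C2^{-j}$. For $l<k$ and $j<J$ we have
\[
y(j,l)\le y(j+1,l)+C(1+j)n^{-1/2}\,y(j,l+1).
\]
We sum this from $j$ to $J-1$ and use downward induction on $l$. Since $2^{-J}$ decays faster than any power of $n$, we obtain $y(j,l)\le C(1+j)^C2^{-j}n^{-(k-l)/2}+Cn^{-k}$. The case $j=l=0$ is the claim.
\end{proof}

We now turn to multigraphs. Given Proposition~\ref{prop:excess}, only rotations are needed.

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Put $D(H)=e(H)+o(H)-|H|$. This is a non-negative integer, which vanishes exactly when all degrees equal two. We must show that $|\av H|\le C_Hn^{-D(H)/2}$.

Let $\deg a\ne2$, and let $H'$ be obtained by moving the chosen half-edge from $a$ to a new vertex $q$. The rotation in the plane of $a$ and $q$ is generated by the divergence-free operator
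\[
\mathcal L=\sum_c\sum_i\big(\partial^i_{ac}\,x^i_{qc}-\partial^i_{qc}\,x^i_{ac}\big).
\]
Thus $\int F\mathcal L\partial_{H'}\rho=0$. Commuting $\mathcal L$ with $\partial_{H'}$ moves one half-edge from $q$ to $a$ or, with the opposite sign, from $a$ to $q$. Hence
\begin{equation}\label{eq:rot}
[H]-\sum_{H^s}[H^s]=\int F\,\partial_{H'}\mathcal L\rho .
\end{equation}
In $\mathcal L\rho$ we expand the coordinates $x^i$ by Lemma~\ref{lem:stein}. The remainders give diagrams with at most $|H|+2$ vertices and excess at least $2M-4$. For large $M$ they are smaller than any prescribed power of $n$, by Proposition~\ref{prop:excess}. Every other term is a multigraph $H''$. It is obtained from $H'$ by joining $c$ to one of $a,q$ by a single edge, and to the other by $m\ge1$ edges. Off the diagonal the term of $x^i$ with $m=1$ is $\delta_i1$, so the terms with $m=1$ cancel unless $c\in\{a,q\}$.

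Compare the parities of the degrees in $H''$ and $H$, counting absent vertices as even. For odd $m$ they agree. For even $m$ there is one change of parity at $c$ and one at $a$ or $q$. We multiply \eqref{eq:rot} by $n^{|H|/2}$ and distinguish three types of terms.
\begin{enumerate}
\item[(i)] The splittings $\av{H^s}$ have coefficient $n^{-1/2}$, and $D(H^s)=D(H)-1$.
\item[(ii)] If $c$ is $q$ or a vertex of $H$, then $\av{H''}$ has coefficient $O(n^{-1/2})$. We have $D(H'')\ge D(H)$, since one vertex and $m+1$ edges are added, and $o$ can decrease, by at most two, only for even $m$.
\item[(iii)] If $c$ is new, then after summation over $c$ the term $\av{H''}$ has coefficient $O(1)$. Here $m\ge2$ and $o$ does not decrease, so $D(H'')\ge D(H)+1$. No degree decreases and $\deg c\ge3$, so also $\ex(H'')\ge\ex(H)+1$.
\end{enumerate}

We prove by induction on $k$ that $|\av H|\le C_{H,k}\,n^{-\min\{k,D(H)\}/2}$ for all $H$. For $k=0$ this is \eqref{eq:bessel}. Assume it for $k$, and let $D(H)\ge k+1$. Then some degree differs from two, and the terms (i) and (ii) are $O(n^{-(k+1)/2})$. The terms (iii) again satisfy $D\ge k+1$, so we expand them in the same way. After $4(k+1)$ rounds the remaining terms have excess at least $4(k+1)$, and they are $O(n^{-(k+1)/2})$ by Proposition~\ref{prop:excess}. This completes the induction. Inserting the resulting bound into (ii) and (iii) gives \eqref{eq:split}.
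\end{proof}

\section{Proof of auxiliary results}\label{app:aux}
\begin{proof}[Proof of Lemma~\ref{lem:stein}]
By iteration it suffices to write $u=\E u+\sum_i\delta_iw_i$. Let $\phi=(u-\E u)f$. For $x\ne0$, the field
\[
W(x)=x\int_1^\infty\phi(tx)\,t^{d-1}\,dt
\]
satisfies $\mathrm{div}\,W=-\phi$. Outside a ball we have $f(tx)\le f(x)e^{-c(t-1)|x|}$ for $t\ge1$. So $W/f$ and all its derivatives grow at most polynomially there. Let $\chi$ be a smooth function that vanishes on this ball and equals one outside a larger one. Then $\phi+\mathrm{div}(\chi W)$ is smooth, has compact support and has integral zero. It therefore equals $-\mathrm{div}\,W_0$ for a smooth compactly supported field $W_0$, which depends on it linearly and continuously. We take $w=(\chi W+W_0)/f$.

The bounds depend only on the constants in Assumption~\ref{ass:law}. These are uniform over mixtures, since $\nabla\log f_s=\pi\nabla\log\tilde f+(1-\pi)\nabla\log f$, with $\pi$ as in the proof of Lemma~\ref{lem:hier}. The statement about the $c_\alpha$ follows by testing against monomials of increasing degree. For the last statement take $M=m$.
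\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:wick}]
Let $H_1,\dots,H_r$ be disjoint unions of cycles, and expand $\E_\gamma\prod_lZ_{H_l}$ over placements. A term vanishes unless every edge, and hence every index that is used, is covered at least twice. By the normalisation, only terms in which each such index is covered exactly twice survive in the limit. In these terms the components are matched in pairs with equal edge sets, and the two members of a pair come from different $H_l$. The expectation factorises over the pairs. This is the diagram formula for moments of Wick products of a Gaussian family, and both claims follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fail}]
Let the coordinates of $y\in V$ be independent and distributed according to a Gauss--Hermite quadrature rule that is exact up to degree $m$. Let $f$ be the density of $\sqrt{1-\vep^2}\,y+\vep g$, with $g$ an independent standard Gaussian vector, and let $f_0=\N(0,2I_0)$. Then Assumption~\ref{ass:law} holds, and the moments match up to order $m$. Below, $C$ does not depend on $\vep$.

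With probability tending to one, $X$ lies in a union of $C^{n^2}$ balls of radius $C\vep n$ whose centres have norm at most $Cn$. Let $A_n$ be the image of this union under $O(n)$. In the operator norm, $O(n)$ has an $\vep$-net with at most $(C/\vep)^{n^2/2}$ elements \cite{Szarek}. So $A_n$ is covered by $(C/\vep)^{n^2/2}$ balls of radius $C\vep n$. Since $n(n-1)\le\dim\X_n\le dn^2$, each of them has Gaussian measure at most $(C\vep)^{n(n-1)}$ for small $\vep$. Hence $\gamma(A_n)\to0$ if $\vep$ is small enough.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Akemann} G.~Akemann, G.~Angermann, N.~Ayg\"un, A.~Mielke, P.~P\"a\ss ler, C.~Raitzig and T.~Winkler. Three non-Hermitian random matrix universality classes of complex edge statistics: spacing ratios and distributions. arXiv:2603.28457.
\bibitem{AK} J.~Alt and T.~Kr\"uger. Local elliptic law. \emph{Bernoulli} 28, 2022.
\bibitem{BL} D.~Bernard and A.~LeClair. A classification of non-Hermitian random matrices. In \emph{Statistical Field Theories}, Kluwer, 2002.
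\bibitem{BG} S.~Bubeck and S.~Ganguly. Entropic CLT and phase transition in high-dimensional Wishart matrices. \emph{Int. Math. Res. Not.}, 2018.
\bibitem{BKLL} S.-S.~Byun, N.-G.~Kang, J.~O.~Lee and J.~Lee. Real eigenvalues of elliptic random matrices. arXiv:2105.11110.
\bibitem{BMS} S.-S.~Byun, L.~Molag and N.~Simm. Large deviations and fluctuations of real eigenvalues of elliptic random matrices. arXiv:2305.02753.
\bibitem{CEK} G.~Cipolloni, L.~Erd\H os and O.~Kolupaiev. Perimeter law for eigenvalues of complex i.i.d.\ matrices. arXiv:2612.33225.
\bibitem{CES} G.~Cipolloni, L.~Erd\H os and D.~Schr\"oder. Edge universality for non-Hermitian random matrices. arXiv:1908.00969.
\bibitem{DF} P.~Donovan and M.~R.~Freislich. \emph{The Representation Theory of Finite Graphs and Associated Algebras}. Carleton Mathematical Lecture Notes 5, 1973.
\bibitem{DY} S.~Dubova and K.~Yang. Bulk universality for complex eigenvalues of real non-symmetric random matrices with i.i.d.\ entries. arXiv:2402.10197.
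\bibitem{EKS} A.~Edelman, E.~Kostlan and M.~Shub. How many eigenvalues of a random matrix are real? \emph{J. Amer. Math. Soc.} 7, 1994.
\bibitem{EY} L.~Erd\H os and H.-T.~Yau. \emph{A Dynamical Approach to Random Matrix Theory}. AMS, 2017.
\bibitem{For} P.~J.~Forrester. Local central limit theorem for real eigenvalue fluctuations of elliptic GinOE matrices. arXiv:2305.09124.
\bibitem{FM} P.~J.~Forrester and A.~Mays. Pfaffian point process for the Gaussian real generalised eigenvalue problem. arXiv:0910.2531.
\bibitem{HKKU} R.~Hamazaki, K.~Kawabata, N.~Kura and M.~Ueda. Universality classes of non-Hermitian random matrices. \emph{Phys. Rev. Research} 2, 2020.
\bibitem{HRS} J.~W.~Helton, R.~Rashidi Far and R.~Speicher. Operator-valued semicircular elements: solving a quadratic matrix equation with positivity constraints. \emph{Int. Math. Res. Not.}, 2007.
\bibitem{Janson} S.~Janson. Orthogonal decompositions and functional limit theorems for random graph statistics. \emph{Mem. Amer. Math. Soc.} 111, 1994.
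\bibitem{KSUS} K.~Kawabata, K.~Shiozaki, M.~Ueda and M.~Sato. Symmetry and topology in non-Hermitian physics. \emph{Phys. Rev. X} 9, 2019.
\bibitem{KKP} A.~Khorunzhy, B.~Khoruzhenko and L.~Pastur. Asymptotic properties of large random matrices with independent entries. \emph{J. Math. Phys.} 37, 1996.
\bibitem{KR} B.~Kostant and S.~Rallis. Orbits and representations associated with symmetric spaces. \emph{Amer. J. Math.} 93, 1971.
\bibitem{KMW} D.~Kunisky, C.~Moore and A.~S.~Wein. Tensor cumulants for statistical inference on invariant distributions. arXiv:2404.18735.
\bibitem{MSY} T.~Mai, R.~Speicher and S.~Yin. The free field: realization via unbounded operators and Atiyah property. \emph{J. Funct. Anal.} 285, 2023.
\bibitem{MO} A.~Maltsev and M.~Osman. Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries. arXiv:2310.11429.
\bibitem{MS} J.~A.~Mingo and R.~Speicher. \emph{Free Probability and Random Matrices}. Springer, 2017.
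\bibitem{Naz} L.~A.~Nazarova. Representations of quivers of infinite type. \emph{Math. USSR Izv.} 7, 1973.
\bibitem{Osman} M.~Osman. Bulk universality for real matrices with independent and identically distributed entries. arXiv:2402.04071.
\bibitem{SX} K.~Schnelli and Y.~Xu. Convergence rate to the Tracy--Widom laws for the largest eigenvalue of Wigner matrices. \emph{Comm. Math. Phys.} 393, 2022.
\bibitem{Szarek} S.~J.~Szarek. Metric entropy of homogeneous spaces. \emph{Banach Center Publ.} 43, 1998.
\bibitem{TV11} T.~Tao and V.~Vu. Random matrices: universality of local eigenvalue statistics. \emph{Acta Math.} 206, 2011.
\bibitem{TVnec} T.~Tao and V.~Vu. Random matrices: localization of the eigenvalues and the necessity of four moments. arXiv:1005.2901.
\bibitem{TV15} T.~Tao and V.~Vu. Random matrices: universality of local spectral statistics of non-Hermitian matrices. \emph{Ann. Probab.} 43, 2015.
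\end{thebibliography}
\end{document}
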